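\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem*{ethm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Holes and clusters in the zero sets of Hecke eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the zeros of Hecke eigenforms fail to equidistribute on scales far above their mean spacing: for almost every prime $q$, some newform of weight two and level $q$ has no zeros in many embedded discs of area $\exp(c\sqrt{\log q/\log\log q})$. The proof uses the resonance method, allows the number of zeros in these discs to be prescribed, and also applies in the weight aspect.
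\end{abstract}

\maketitle

\section{Introduction}

The zeros of holomorphic Hecke eigenforms are among the basic objects of arithmetic quantum chaos. By the valence formula, a cusp form $f$ of weight $k$ has on average $k/4\pi$ zeros per unit of hyperbolic area. Let $Z_f(z,\rho)$ count its zeros, with multiplicity, in the open hyperbolic disc $B(z,\rho)$. For discs which embed in the modular curve one expects that
\begin{equation}\label{equi}
Z_f(z,\rho)\sim\mu,\qquad \mu:=k\sinh^2(\rho/2),
\end{equation}
once $\mu$ is large enough. For eigenforms of level one and fixed discs, Rudnick \cite{Ru} deduced \eqref{equi} as $k\to\infty$ from equidistribution of mass, which was later proved by Holowinsky--Soundararajan \cite{HS}. Lester--Matom\"aki--Radziwi\l\l{} \cite{LMR} allowed $\rho$ to shrink like a negative power of $\log k$, and like a negative power of $k$ on the Lindel\"of hypothesis. In the level aspect, equidistribution of mass was proved by Nelson \cite{Ne}. Here the zeros are of particular interest in weight two, where they give the critical points of modular parametrisations studied by Mazur--Swinnerton-Dyer \cite{MSD}.

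How large must $\mu$ be for \eqref{equi} to hold for every eigenform? The usual guide is the model of Gaussian analytic functions. In the planar model, which corresponds to large weight, a disc is free of zeros with probability $\exp(-\Theta(\mu^2))$ by work of Sodin--Tsirelson \cite{ST}. In the hyperbolic model of weight two the probability is $\exp(-\Theta(\mu\log^2\mu))$ by work of Buckley--Nishry--Peled--Sodin \cite{BNPS}. There are about $q/12$ newforms of weight two and prime level $q$, on a surface of area about $\pi q/3$. The model therefore suggests that none of them has a zero-free disc of area larger than $\log q$. The purpose of this paper is to decide whether any power of $\log q$ suffices.

Some irregularities are already known. Ghosh--Sarnak \cite{GS} showed that high in the cusp many zeros lie on two vertical geodesics. Away from the cusp, Iwaniec--Sarnak \cite{IS} and Mili\'cevi\'c \cite{Mi} proved that Hecke--Maa\ss\ forms take large values at CM points, and Lau \cite{La} obtained large values in the level aspect. Humphries \cite{Hu} deduced from \cite{Mi} that \emph{mass} does not equidistribute within a power of a logarithm of the Planck scale. However, a large value does not by itself locate any zeros, since the form may be just as large nearby. We know of no earlier obstruction to \eqref{equi} in embedded discs away from the cusps when $\mu\to\infty$. Our first result shows that no power of $\log q$ suffices. Throughout we write
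\[
V=\sqrt{\frac{\log Q}{\log\log Q}}.
\]

\begin{thm}\label{level thm}
There is an absolute constant $c>0$ such that the following holds for large $Q$ and all but $O(Q^{1/3})$ primes $q\in[Q,2Q]$. Let $1\leqs\rho\leqs cV$ and $\mu=2\sinh^2(\rho/2)$. Then there are at least $e^{cV}$ disjoint embedded discs of radius $\rho$ in $\Gamma_0(q)\backslash\mb{H}$ such that, for every integer $0\leqs m\leqs\rho\mu$, some newform of weight $2$ and level $q$ has exactly $m$ zeros in each of them.
\end{thm}

\begin{rem}
Take $\rho=cV$. Then $m=0$ gives holes of area at least $e^{cV}$, whilst $m=\lfloor\rho\mu\rfloor$ gives discs that are overcrowded by an unbounded factor. The exceptional primes come only from possible zeros of Dirichlet $L$-functions in $\Re s>19/20$. There are none if one uses the zero-free half-plane of the recent preprint \cite{OAI}, on which we do not rely.
\end{rem}

The same argument works in the weight aspect, where it shows that \eqref{equi} can fail although $\mu\to\infty$.

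\begin{thm}\label{weight thm}
Let $A\geqs1$. There is a constant $c=c(A)>0$ such that the following holds for large $Q$ and all but $O(Q^{1/3})$ even $k\in[Q,2Q]$. Suppose that $\mu=k\sinh^2(\rho/2)$ satisfies $1\leqs\mu\leqs cV$. Then there are at least $e^{cV}$ disjoint embedded discs of radius $\rho$ in $SL_2(\mb{Z})\backslash\mb{H}$ such that, for every integer $0\leqs m\leqs A\mu$, some cuspidal Hecke eigenform of weight $k$ has exactly $m$ zeros in each of them.
\end{thm}

\begin{rem}
The centres are the Heegner points of a single discriminant which grows with $Q$. By Duke's theorem \cite{Du}, any fixed open set therefore contains a positive proportion of the discs. Their area can be taken within a factor $O(\sqrt{\log\log k})$ of the largest hole predicted by the planar model.
\end{rem}

Let us outline the proof. In a disc coordinate $w$ centred at a Heegner point, the zeros of $f$ are those of a power series $\sum_j u_j(f)w^j$. By Rouch\'e's theorem there are exactly $m$ of them in $|w|<t$ if
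\begin{equation}\label{key}
|u_m(f)|t^m-\sum_{j\neq m}|u_j(f)|t^j>0.
\end{equation}
We apply the Cauchy--Schwarz inequality to the sum and average over $f$ against the square of a resonator of the kind introduced by Soundararajan \cite{So}. After a Fourier transform over the class group, the coefficients $u_j(f)$ become periods indexed by Hecke characters of an imaginary quadratic field. A resonator tuned to one character enlarges its period, and has little effect on the periods of characters that do not correlate with it. The enlarged period enters at all of the Heegner points with the same modulus, so we obtain \eqref{key} at all of them simultaneously.

The main difficulty is that $\exp(cV)$ characters must be told apart using primes of size $(\log Q)^{O(1)}$. For a fixed field this is beyond the classical zero-free regions. We therefore let the discriminant grow like $\exp(cV)$ and choose it with a zero-density estimate. The resulting loss of a class number is absorbed by the resonator.

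We end with some comments on related work. The use of a resonator at CM points is due to Mili\'cevi\'c \cite{Mi}. The idea of enlarging one $L$-value whilst holding others down is due to Gun--Kohnen--Soundararajan \cite{GKS}. Heap--Li \cite{HL} detect simultaneous large values by testing a pointwise inequality against a resonator, as we do with \eqref{key}. By Waldspurger's formula \cite{Wa} the squares of our periods are central $L$-values, and from this viewpoint Proposition \ref{moment prop} below is a relative of the average formulae of Michel--Ramakrishnan \cite{MR} and Feigon--Whitehouse \cite{FW}. We give a direct proof, since we need uniformity in the infinity type. Our results are lower bounds, and we do not determine the true size of the largest hole.

\section{Background on Heegner points and Hecke characters}

Let $k\geqs2$ be even, let $q$ be $1$ or a prime, and put $\Gamma=\Gamma_0(q)$. For a real matrix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of positive determinant write $(g|\gamma)(z)=(\det\gamma)^{k/2}(cz+d)^{-k}g(\gamma z)$. Let $L^2_k$ be the space of functions with $g|\gamma=g$ for $\gamma\in\Gamma$ and
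\[
\|g\|^2=\int_{\Gamma\backslash\mb{H}}|g|^2y^k\,d\nu<\infty,\qquad d\nu=y^{-2}dx\,dy.
\]
For $(n,q)=1$ let $M_n$ be the set of integer matrices of determinant $n$ whose lower left entry is divisible by $q$. The Hecke operator
\[
T_ng=n^{-1/2}\sum_{\gamma\in\Gamma\backslash M_n}g|\gamma
\]
is self-adjoint on $L_k^2$ and has norm at most $n^{-1/2}\sum_{d\mid n}d\ll n$. It preserves the space $S_k$ of cusp forms, so it commutes with the orthogonal projection $\Pi$ onto $S_k$. Let $\mc{F}$ be an orthonormal basis of $S_k$ with $T_nf=\lambda_f(n)f$. The eigenvalues are real and satisfy
\begin{equation}\label{hecke}
\lambda_f(n_1)\lambda_f(n_2)=\sum_{d\mid(n_1,n_2)}\lambda_f(n_1n_2/d^2).
\end{equation}

\begin{lem}\label{gap lem}
If $g\in L^2_k$ is smooth and compactly supported modulo $\Gamma$ then, with an absolute implied constant,
\[
\|g-\Pi g\|^2\ll\int_{\Gamma\backslash\mb{H}}\Big|\frac{\partial g}{\partial\ol z}\Big|^2y^{k+2}\,d\nu.
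\]
\end{lem}

\begin{proof}
We use the standard spectral theory of the weight $k$ Laplacian $\Delta_k$ (see \cite[Section 4]{DFI}). Four times the integral is the quadratic form of the operator $-\Delta_k+\frac k2(\frac k2-1)$ evaluated at $y^{k/2}g$, and the kernel of this operator is $y^{k/2}S_k$. Every other point of the spectrum of $-\Delta_k$ either equals $\frac l2(1-\frac l2)$ for an even $l$ with $2\leqs l<k$, or lies in the non-zero spectrum of $-\Delta_0$. The latter is contained in $[3/16,\infty)$ by Selberg's theorem \cite{Se}. Hence the operator is at least $3/16$ on the orthogonal complement of its kernel.
\end{proof}

We next introduce local expansions. For a column vector $\omega=(\omega_1,\omega_2)\in\mb{C}^2$ with $\vol(\omega):=\Im(\omega_1\ol\omega_2)>0$, put $z_\omega=\omega_1/\omega_2$ and
\[
w=\frac{\omega_2z-\omega_1}{\ol\omega_2z-\ol\omega_1},\qquad
\phi_{j,\omega}(z)=\Big(\frac{k-1}{4\pi}\Big)^{1/2}\binom{k+j-1}{j}^{1/2}\frac{(4\vol(\omega))^{k/2}}{(\ol\omega_2z-\ol\omega_1)^k}\,w^j\qquad(j\geqs0).
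\]
Then $z\mapsto w$ maps $\mb{H}$ onto the unit disc and $|w|=\tanh(\frac12\dist(z,z_\omega))$. Direct calculation gives
\begin{equation}\label{transf}
\phi_{j,\gamma\omega}|\gamma=\phi_{j,\omega},\qquad \phi_{j,\alpha\omega}=(\alpha/|\alpha|)^{k+2j}\phi_{j,\omega}
\end{equation}
for $\gamma\in GL_2^+(\mb{R})$ and $\alpha\in\mb{C}^\times$, along with
\begin{equation}\label{size}
|\phi_{j,\omega}|^2y^k=\frac{k-1}{4\pi}\binom{k+j-1}{j}|w|^{2j}(1-|w|^2)^k.
\end{equation}
In the variable $u=|w|^2$ the measure $d\nu$ pushes forward to $4\pi(1-u)^{-2}du$. Thus $|\phi_{j,\omega}|^2y^kd\nu$ is a probability measure on $\mb{H}$, and bounding $u^j$ by $1$ gives
\begin{equation}\label{mass}
\int_{\dist(z,z_\omega)\geqs\delta}|\phi_{j,\omega}|^2y^k\,d\nu\leqs\binom{k+j-1}{j}\cosh(\delta/2)^{2-2k}.
\end{equation}
The $\phi_{j,\omega}$ are mutually orthogonal on every circle centred at $z_\omega$, and each holomorphic $f$ has an expansion $f=\sum_{j\geqs0}c_j(f;\omega)\phi_{j,\omega}$.

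Now let $D\equiv3\bmod4$ be a prime greater than $3$ and let $K=\mb{Q}(\sqrt{-D})$. The units of $K$ are $\pm1$ and its class number $h$ is odd. If $q$ is prime we assume that it splits as $\mf{q}\ol{\mf{q}}$, and if $q=1$ we put $\mf{q}=\mc{O}_K$. Let $\mc{A}$ be a set of representatives of the ideal classes. For each $\mf{a}\in\mc{A}$ choose $\omega_{\mf{a}}=(\omega_1,\omega_2)$ with
\[
\mf{a}=\mb{Z}\omega_1+\mb{Z}\omega_2,\qquad\mf{q}^{-1}\mf{a}=\mb{Z}\omega_1+\mb{Z}\,\omega_2/q,\qquad\vol(\omega_{\mf{a}})=\tfrac12\sqrt D\,N\mf{a}.
\]
The points $z_{\mf{a}}=z_{\omega_{\mf{a}}}$ are our Heegner points. They repel their Hecke translates in the following sense.

\begin{lem}\label{sep lem}
Let $\mf{a},\mf{b}\in\mc{A}$ and $\gamma\in M_n$. Then either $\gamma\omega_{\mf{a}}=\alpha\omega_{\mf{b}}$ for some $\alpha\in K^\times$, or
\[
\sinh^2\big(\tfrac12\dist(\gamma z_{\mf{a}},z_{\mf{b}})\big)\geqs\frac{q}{Dn}.
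\]
The map $\gamma\mapsto\alpha\mf{b}\mf{a}^{-1}$ is a bijection from the matrices of the first kind, modulo $\pm1$, to the integral ideals of norm $n$ in the class of $\mf{b}\mf{a}^{-1}$.
\end{lem}

\begin{proof}
Write $\omega'=\gamma\omega_{\mf{a}}$ and $\omega=\omega_{\mf{b}}$. Then
\[
\sinh^2\big(\tfrac12\dist(\gamma z_{\mf{a}},z_{\mf{b}})\big)=\frac{|\omega_1'\omega_2-\omega_2'\omega_1|^2}{4\vol(\omega')\vol(\omega)}=\frac{|\omega_1'\omega_2-\omega_2'\omega_1|^2}{Dn\,N\mf{a}\,N\mf{b}}.
\]
We have $\omega_2\in\ol{\mf{q}}\mf{b}$, and $\omega_2'\in\ol{\mf{q}}\mf{a}$ by the congruence in the definition of $M_n$. So $\omega_1'\omega_2-\omega_2'\omega_1$ lies in $\ol{\mf{q}}\mf{a}\mf{b}$. It is therefore zero or has norm at least $q\,N\mf{a}\,N\mf{b}$, which gives the two alternatives.

In the first case $\alpha\mf{b}$ has index $n$ in $\mf{a}$. Conversely, any $\alpha$ with this property determines an integer matrix $\gamma$ of determinant $n$, and the inclusion $\alpha\mf{q}^{-1}\mf{b}\subset\mf{q}^{-1}\mf{a}$ shows that $\gamma\in M_n$. The ideal $\alpha\mf{b}\mf{a}^{-1}$ determines $\alpha$ up to sign.
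\end{proof}

For even $\ell$ let $\Xi_\ell$ be the set of characters $\xi$ of the group of fractional ideals such that $\xi((\alpha))=(\alpha/|\alpha|)^\ell$. There are $h$ of these, and any two differ by a class group character. For $\xi\in\Xi_{k+2j}$ we define the period
\[
W_\xi(f)=h^{-1/2}\sum_{\mf{a}\in\mc{A}}\xi(\mf{a})c_j(f;\omega_{\mf{a}}),
\]
so that by orthogonality
\begin{equation}\label{inversion}
c_j(f;\omega_{\mf{a}})=h^{-1/2}\sum_{\xi\in\Xi_{k+2j}}\ol{\xi(\mf{a})}\,W_\xi(f).
\end{equation}

Put $a_\xi(n)=\sum_{N\mf{c}=n}\xi(\mf{c})$. This is multiplicative and bounded by the divisor function. Since $\xi(\ol{\mf{c}})=\ol{\xi(\mf{c})}$, it is also real, and for primes $p\neq D$ we have
\begin{equation}\label{product}
a_\xi(p)a_{\xi'}(p)=a_{\xi\xi'}(p)+a_{\xi\ol{\xi'}}(p),\qquad a_1(p)=1+\chi_{-D}(p).
\end{equation}
As $h$ is odd, no $\xi\neq1$ is real. By Hecke's theorem (see \cite[Chapter 12]{Iw}), for $1\neq\xi\in\Xi_\ell$ the $a_\xi(n)$ are then the normalised eigenvalues of a cuspidal newform $\pi_\xi$ of weight $|\ell|+1$, level $D$ and character $\chi_{-D}$. Its analytic conductor is $\ll D(|\ell|+1)^2$.

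Finally, we quote a special case of a result of Thorner--Zaman \cite{TZ}.

\begin{ethm}[Zero-density estimate]
Let $N_\pi(\sigma,T)$ count the zeros of $L(s,\pi)$ with $\Re s>\sigma$ and $|\Im s|\leqs T$. There is an absolute constant $B\geqs1$ such that, for $C,T\geqs2$ and $1/2\leqs\sigma\leqs1$,
\begin{equation}\label{density}
\sum_\pi N_\pi(\sigma,T)\ll(CT)^{B(1-\sigma)}.
\end{equation}
Here $\pi$ runs over the cuspidal automorphic representations of $GL(1)$ and $GL(2)$ over $\mb{Q}$ with central character of finite order and analytic conductor at most $C$.
\end{ethm}

\section{Prescribing the number of zeros:\\ set-up and proofs of Theorems \ref{level thm} and \ref{weight thm}}

In this section we fix our parameters, state three propositions and deduce the theorems from them. We treat the following two cases together:
\begin{itemize}
\item[(L)] $k=2$ and $q\in[Q,2Q]$ is prime;
\item[(W)] $q=1$ and $k\in[Q,2Q]$ is even.
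\end{itemize}
In both cases $\mc{F}$ consists of multiples of newforms and $|\mc{F}|\ll Q$. Put $\eta=1/(20B)$ and
\[
Y=(\log Q)^{10/\eta},\qquad H=\Big\lfloor\frac{\log Q}{200\log Y}\Big\rfloor,\qquad\kappa=\frac{\sqrt H}{10},\qquad X=e^{\kappa/10}.
\]
Note that $\kappa\asymp V$ with absolute constants, so $X=Q^{o(1)}$ exceeds every fixed power of $\log Q$. We also set
\[
(J,\rho_0)=
\begin{cases}
(\lfloor X/5\rfloor,\ \tfrac14\log Q)&\text{in case (L)},\\
(\lfloor2(\log Q)^2\rfloor,\ Q^{-1/4})&\text{in case (W)}.
\end{cases}
\]
Call a prime $D\in[X,2X]$ \emph{admissible} if $D\equiv3\bmod4$ and, in case (L), $q$ splits in $\mb{Q}(\sqrt{-D})$. For such $D$ let
\[
\Xi=\bigcup_{0\leqs j\leqs J}\Xi_{k+2j}.
\]
For large $Q$ we have
\begin{equation}\label{room}
\sinh^2\rho_0<\frac q{Dn}\qquad\text{for }n\leqs Q^{1/3}.
\end{equation}
In particular, Lemma \ref{sep lem} with $n=1$ shows that the $h$ discs $B(z_{\mf{a}},\rho_0)$ are embedded and disjoint in $\Gamma\backslash\mb{H}$.

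Given $\xi_0\in\Xi$, let $r$ be the multiplicative function supported on squarefree integers with
\[
r(p)=
\begin{cases}
\kappa\,a_{\xi_0}(p)/\sqrt p&\text{for }Y<p\leqs Y^2,\\
0&\text{otherwise}.
\end{cases}
\]
Our resonator is
\[
R(f)=\sideset{}{'}\sum_n r(n)\lambda_f(n),
\]
where the dash restricts to $n$ with at most $H$ prime factors. Only $n\leqs Y^{2H}\leqs Q^{1/100}$ contribute and $|r(n)|\leqs1$, so $R(f)\ll Q^{1/50}$.

\begin{prop}\label{field prop}
For all but $O(Q^{1/3})$ values of $q$ in case {\rm(L)}, or of $k$ in case {\rm(W)}, there is an admissible $D$ such that, uniformly for $\xi,\xi'\in\Xi$,
\begin{equation}\label{orth}
\sum_{Y<p\leqs Y^2}\frac{a_\xi(p)a_{\xi'}(p)}{p}=
\begin{cases}
\log2+o(1)&\text{if }\xi=\xi',\\
o(1)&\text{otherwise}.
\end{cases}
\end{equation}
\end{prop}

\begin{prop}\label{moment prop}
Let $D$ be admissible and $Q$ large. For $\xi\in\Xi$ and $n\leqs Q^{1/3}$ we have
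\begin{equation}\label{moment}
\sum_{f\in\mc{F}}\lambda_f(n)|W_\xi(f)|^2=\frac{a_\xi(n)}{\sqrt n}+O(nQ^{-1/9}).
\end{equation}
Moreover, if $f\in\mc{F}$, $\mf{a}\in\mc{A}$ and $\dist(z,z_{\mf{a}})\leqs\rho_0/2$, then
\begin{equation}\label{sup}
|f(z)/\phi_{0,\omega_{\mf{a}}}(z)|\leqs2\cosh^k\big(\tfrac12\dist(z,z_{\mf{a}})\big).
\end{equation}
\end{prop}

\begin{prop}\label{res prop}
Let $D$ be as in Proposition \ref{field prop} and put $\mc{N}=\prod_p(1+r(p)^2)$. For large $Q$ and all $\xi\in\Xi$ with $\xi\neq\xi_0$,
\[
\sum_{f\in\mc{F}}R(f)^2|W_{\xi_0}(f)|^2\geqs\mc{N}e^{13\kappa/10},\qquad
\sum_{f\in\mc{F}}R(f)^2|W_\xi(f)|^2\leqs\mc{N}e^{\kappa/10}.
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{level thm} and \ref{weight thm}]
Take $D$ from Proposition \ref{field prop}. Our discs are the $B(z_{\mf{a}},\rho)$. In both cases $4\rho\leqs\rho_0$ for large $Q$, so they are embedded and disjoint. By Siegel's theorem their number is $h\geqs X^{1/3}\geqs e^{cV}$ if $c$ is small.

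Put $t=\tanh(\rho/2)$ and
\[
b_j=\binom{k+j-1}{j}^{1/2}t^j,\qquad S=\sum_{j\geqs0}b_j\geqs1.
\]
In case (L) we have $S\leqs(1-t)^{-2}\leqs e^{2\rho}$ and
\[
b_m\geqs t^m=(1+2/\mu)^{-m/2}\geqs e^{-m/\mu}\geqs e^{-\rho}.
\]
In case (W) we have $\mu/2\leqs kt^2\leqs\mu$, and the Cauchy--Schwarz inequality gives
\[
S^2\leqs2\sum_{j\geqs0}2^jb_j^2=2(1-2t^2)^{-k}\leqs2e^{4\mu}.
\]
Here $b_m^2\geqs(kt^2)^m/m!\geqs(2A)^{-A\mu}$, on using $m!\leqs(A\mu)^m$. Since $h\leqs2X$, we conclude in both cases that for $c$ small enough
\begin{equation}\label{budget}
hS/b_m\leqs e^{\kappa/2}.
\end{equation}
For small $c$ we also have $m\leqs J$ and $J\geqs G(\log Q)^2$, where $G=\cosh^2(\rho/2)$.

We next dispose of the terms with $j>J$. The circle $\dist(z,z_{\mf{a}})=2\rho$ is given by $|w|=\tanh\rho$, and $t/\tanh\rho=(1+t^2)/2=1-1/(2G)$. Cauchy's estimate on this circle and \eqref{sup} give, for every $f\in\mc{F}$,
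\begin{equation}\label{tail}
\sum_{j>J}b_j|c_j(f;\omega_{\mf{a}})|\leqs2\cosh^k(\rho)\sum_{j>J}\Big(1-\frac1{2G}\Big)^j\leqs4G\cosh^k(\rho)\,e^{-J/(2G)}\leqs Q^{-3}.
\end{equation}
In the last step we used $G\leqs\cosh^k(\rho)\leqs Q$. Indeed, $\cosh^k(\rho)$ is at most $e^{2\rho}$ in case (L) and at most $e^{2\mu}$ in case (W).

Now choose any $\xi_0\in\Xi_{k+2m}$, and write $b_\xi=b_j$ for $\xi\in\Xi_{k+2j}$. We claim that some $f\in\mc{F}$ satisfies
\begin{equation}\label{dominate}
b_m|W_{\xi_0}(f)|>\sum_{\xi\in\Xi,\ \xi\neq\xi_0}b_\xi|W_\xi(f)|+Q^{-2}.
\end{equation}
If not, then since $\sum_{\xi\in\Xi}b_\xi\leqs hS$, every $f$ satisfies
\[
b_m^2|W_{\xi_0}(f)|^2\leqs2hS\sum_{\xi\in\Xi,\ \xi\neq\xi_0}b_\xi|W_\xi(f)|^2+2Q^{-4}.
\]
Multiplying by $R(f)^2$, summing over $f$ and applying Proposition \ref{res prop} gives
\[
b_m^2\mc{N}e^{13\kappa/10}\leqs2(hS)^2\mc{N}e^{\kappa/10}+o(1).
\]
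As $hS\geqs1$ and $\mc{N}\geqs1$, this and \eqref{budget} imply $e^{6\kappa/5}\leqs3e^\kappa$, which is false for large $Q$.

Take $f$ satisfying \eqref{dominate} and let $\mf{a}\in\mc{A}$ be arbitrary. By \eqref{inversion},
\[
\frac{\sqrt h\,f}{\phi_{0,\omega_{\mf{a}}}}=\ol{\xi_0(\mf{a})}\,W_{\xi_0}(f)\binom{k+m-1}{m}^{1/2}w^m+E(w),
\]
where $E$ is holomorphic in the unit disc. On $|w|=t$ the modulus of the first term is the left side of \eqref{dominate}, whilst \eqref{tail} shows that $|E(w)|$ is at most the right side. Since $\phi_{0,\omega_{\mf{a}}}$ has no zeros, Rouch\'e's theorem gives $Z_f(z_{\mf{a}},\rho)=m$.
\end{proof}

\section{Choosing the field: Proof of Proposition \ref{field prop}}

Let $T=(\log Q)^3$ and call $\pi$ \emph{bad} if $N_\pi(1-\eta,T)>0$. By \eqref{density} and the choice of $\eta$, for $C\geqs T$ we have
\begin{equation}\label{bad}
\#\{\text{bad }\pi\text{ of analytic conductor at most }C\}\ll C^{1/10}.
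\end{equation}

Suppose that $\pi$ is a non-trivial primitive Dirichlet character or one of the $\pi_\xi$, that its analytic conductor is at most $Q^3$, and that it is not bad. Write $a_\pi(n)$ for its coefficients. For $Y\leqs x\leqs Q$, the truncated explicit formula \cite[(5.53)]{IK} gives
\[
\sum_{p\leqs x}a_\pi(p)\log p=-\sum_{|\Im\varrho|\leqs T}\frac{x^\varrho-1}{\varrho}+O\Big(\frac{x(\log Q)^2}{T}+\sqrt x\log x\Big),
\]
where $\varrho$ runs over the non-trivial zeros of $L(s,\pi)$. The sum has $O(T\log Q)$ terms, each of modulus at most $x^{1-\eta}\log x$. Since $x^\eta\geqs(\log Q)^{10}$, we obtain the first of the bounds
\begin{equation}\label{pnt}
\sum_{p\leqs x}a_\pi(p)\log p\ll\frac x{\log Q},\qquad\sum_{Y<p\leqs Y^2}\frac{a_\pi(p)}p\ll\frac1{\log Q},
\end{equation}
and the second follows by partial summation.

We first check that there are $\gg X/\log X$ admissible primes. In case (W) this is the prime number theorem for the progression $3\bmod4$. In case (L), discard those $q$ for which $(\frac\cdot q)$ or $\chi_{-4}(\frac\cdot q)$ is bad. By \eqref{bad} there are $O(Q^{1/10})$ of them. Admissibility is detected by
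\[
\tfrac14\big(1-\chi_{-4}(D)\big)\Big(1+\Big(\frac{-D}q\Big)\Big),
\]
so for the remaining $q$ the claim follows from \eqref{pnt} and the prime number theorem modulo $4$.

Next discard those $D$ for which $\chi_{-D}$ is bad, or for which $\pi_\xi$ is bad for some $1\neq\xi\in\Xi_\ell$ with $|\ell|\leqs X$. These representations have analytic conductor $O(X^3)$, and each determines $D$ as its level. By \eqref{bad} only $O(X^{3/10})$ values of $D$ are lost, so some admissible $D$ remains. We fix one. In case (W) this choice does not depend on $k$.

In case (W) we finally discard those $k$ for which $\pi_\xi$ is bad for some $\xi\in\Xi_\ell$ with $2k\leqs\ell\leqs2k+X$. These forms have analytic conductor at most $Q^3$, so $O(Q^{3/10})$ of them are bad. Each determines $\ell$ through its weight and hence excludes $O(X)$ values of $k$. In all we lose $O(Q^{1/3})$ weights.

Now let $\xi,\xi'\in\Xi$. Then $\xi\ol{\xi'}\in\Xi_\ell$ with $|\ell|\leqs2J\leqs X$. Also $\xi\xi'\in\Xi_\ell$ with $2k\leqs\ell\leqs2k+4J$, and in case (L) this is at most $X$. Thus \eqref{pnt} applies to $\xi\xi'$, to $\chi_{-D}$, and to $\xi\ol{\xi'}$ unless $\xi=\xi'$. Since $\sum_{Y<p\leqs Y^2}1/p=\log2+o(1)$, the estimate \eqref{orth} follows from \eqref{product}.

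\section{Twisted second moments: Proof of Proposition \ref{moment prop}}

The holomorphic Poincar\'e series attached to $\phi_{j,\omega}$ does not converge absolutely in weight two. We work with a truncated series instead, and return to holomorphic forms with Lemma \ref{gap lem}.

\subsection{Truncated Poincar\'e series}

Let $\xi\in\Xi_{k+2j}$ with $j\leqs J$, and let $\tau_j$ be the integral in \eqref{mass} with $\delta=\rho_0/2$. In case (L) we have $\tau_j\leqs4(J+1)Q^{-1/8}$. In case (W) we have $\tau_j\leqs(3Q)^J\exp(-c'\sqrt Q)$ for an absolute $c'>0$. So in both cases
\begin{equation}\label{tau}
(1+\rho_0^{-2})\tau_j\ll Q^{-1/9}.
\end{equation}

Fix a smooth function $0\leqs\Phi\leqs1$ which equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$, and put
\[
\psi_\omega(z)=\Phi\big(\dist(z,z_\omega)/\rho_0\big)\phi_{j,\omega}(z).
\]
These functions also satisfy \eqref{transf}. Write $\langle\cdot,\cdot\rangle_{\mb{H}}$ for the inner product on $\mb{H}$ with respect to $y^kd\nu$. The numbers $I_1=\langle\phi_{j,\omega},\psi_\omega\rangle_{\mb{H}}$ and $I_2=\langle\psi_\omega,\psi_\omega\rangle_{\mb{H}}$ are independent of $\omega$ and lie in $[1-\tau_j,1]$. Define
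\[
P=h^{-1/2}\sum_{\mf{a}\in\mc{A}}\ol{\xi(\mf{a})}\sum_{\gamma\in\Gamma/\pm1}\psi_{\gamma\omega_{\mf{a}}}\in L_k^2.
\]
Unfolding and using orthogonality on circles, we find that
\begin{equation}\label{pairing}
\langle f,P\rangle=I_1W_\xi(f)\qquad(f\in\mc{F}).
\end{equation}

The terms of $P$ have disjoint supports, by Lemma \ref{sep lem} and \eqref{room}. Moreover $\partial\psi_\omega/\partial\ol z$ vanishes on $B(z_\omega,\rho_0/2)$, and elsewhere $y|\partial\psi_\omega/\partial\ol z|\ll\rho_0^{-1}|\phi_{j,\omega}|$. Hence Lemma \ref{gap lem} and \eqref{tau} give
\begin{equation}\label{almost hol}
\|P-\Pi P\|^2\ll\rho_0^{-2}\tau_j\ll Q^{-1/9}.
\end{equation}

\subsection{Computing the mean value}

Let $n\leqs Q^{1/3}$, so that $(n,q)=1$. By \eqref{transf} we have $\psi_\omega|\gamma=\psi_{n\gamma^{-1}\omega}$ for $\gamma\in M_n$, and the map $\gamma\mapsto n\gamma^{-1}$ permutes $M_n$. Unfolding therefore gives
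\[
\langle T_nP,P\rangle=\frac1{h\sqrt n}\sum_{\mf{a},\mf{b}\in\mc{A}}\ol{\xi(\mf{a})}\,\xi(\mf{b})\sum_{\gamma\in M_n/\pm1}\langle\psi_{\gamma\omega_{\mf{a}}},\psi_{\omega_{\mf{b}}}\rangle_{\mb{H}}.
\]
By Lemma \ref{sep lem} and \eqref{room}, the two supports are disjoint unless $\gamma\omega_{\mf{a}}=\alpha\omega_{\mf{b}}$. In that case the inner product is $(\alpha/|\alpha|)^{k+2j}I_2$, and
\[
\ol{\xi(\mf{a})}\,\xi(\mf{b})(\alpha/|\alpha|)^{k+2j}=\xi(\mf{c}),\qquad\mf{c}=\alpha\mf{b}\mf{a}^{-1}.
\]
For fixed $\mf{a}$, each integral ideal $\mf{c}$ of norm $n$ arises exactly once as $\mf{b}$ and $\gamma$ vary. Thus
\[
\langle T_nP,P\rangle=I_2\frac{a_\xi(n)}{\sqrt n}.
\]

On the other hand $T_n$ commutes with $\Pi$, so \eqref{pairing} and \eqref{almost hol} give
\begin{align*}
\langle T_nP,P\rangle&=\langle T_n\Pi P,\Pi P\rangle+\langle T_n(P-\Pi P),P-\Pi P\rangle\\
&=I_1^2\sum_{f\in\mc{F}}\lambda_f(n)|W_\xi(f)|^2+O(nQ^{-1/9}).
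\end{align*}
Since $I_1,I_2=1+O(Q^{-1/9})$ and $a_\xi(n)\ll\sqrt n$, this proves \eqref{moment}.

\subsection{The pointwise bound}

If $\dist(z,z_{\mf{a}})\leqs\rho_0/2$ then $B(z,\rho_0/2)$ embeds in $\Gamma\backslash\mb{H}$. Expand $f$ with respect to $\omega=(z,1)$. Orthogonality on this disc gives $|c_0(f;\omega)|^2(1-\tau_0)\leqs\|f\|^2=1$, so $|c_0(f;\omega)|\leqs2$. By \eqref{size},
\[
|f(z)|^2y^k=\frac{k-1}{4\pi}|c_0(f;\omega)|^2,\qquad
|\phi_{0,\omega_{\mf{a}}}(z)|^2y^k=\frac{k-1}{4\pi}\cosh^{-2k}\big(\tfrac12\dist(z,z_{\mf{a}})\big),
\]
and \eqref{sup} follows on dividing.

\section{Resonated moments: Proof of Proposition \ref{res prop}}

Let $\xi\in\Xi$, where we allow $\xi=\xi_0$, and put $g(n)=a_\xi(n)/\sqrt n$. Expanding the square and applying \eqref{hecke} and \eqref{moment} gives
\[
\sum_{f\in\mc{F}}R(f)^2|W_\xi(f)|^2=\sideset{}{'}\sum_{n_1,n_2}r(n_1)r(n_2)\sum_{d\mid(n_1,n_2)}g\Big(\frac{n_1n_2}{d^2}\Big)+O(Q^{1/20-1/9}).
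\]
For the error term we used that there are at most $Q^{3/100}$ triples $(n_1,n_2,d)$, each with $n_1n_2\leqs Q^{1/50}$. If we drop the restriction on the number of prime factors, the main term becomes
\[
\mc{E}_\xi=\prod_{Y<p\leqs Y^2}\Big(1+2r(p)g(p)+r(p)^2\big(1+g(p^2)\big)\Big).
\]

Since $|a_\xi(p)|,|a_{\xi_0}(p)|\leqs2$ and $4\log2<3$, for large $Q$ we have
\begin{equation}\label{sums}
\sum_pr(p)^2\leqs3\kappa^2,\qquad\sum_p|r(p)g(p)|\leqs3\kappa,\qquad|g(p^2)|\leqs\frac3p.
\end{equation}
To bound the added terms we use Rankin's trick, attaching a factor $2$ to each prime dividing $n_1$. By symmetry in $n_1$ and $n_2$, they contribute at most
\[
2^{1-H}\prod_{Y<p\leqs Y^2}\Big(1+3|r(p)g(p)|+2r(p)^2\Big(1+\frac3p\Big)\Big)\leqs2^{1-H}\exp(9\kappa+7\kappa^2).
\]
This is $o(1)$ because $\kappa^2=H/100$.

Finally, $r(p)^2\leqs4\kappa^2/Y$ and $|r(p)g(p)|\leqs4\kappa/Y$ for every $p$. Together with \eqref{sums} this gives
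\[
\log\frac{\mc{E}_\xi}{\mc{N}}=2\sum_pr(p)g(p)+O\Big(\frac{\kappa^3}Y\Big)=2\kappa\sum_{Y<p\leqs Y^2}\frac{a_{\xi_0}(p)a_\xi(p)}p+o(1).
\]
By \eqref{orth} the right side is $(2\log2+o(1))\kappa$ when $\xi=\xi_0$, and is $o(\kappa)$ uniformly for $\xi\neq\xi_0$. As $2\log2>13/10$ and $\mc{N}\geqs1$, both bounds of Proposition \ref{res prop} follow.

\begin{thebibliography}{99}

\bibitem{BNPS} J. Buckley, A. Nishry, R. Peled and M. Sodin, \emph{Hole probability for zeroes of Gaussian Taylor series with finite radii of convergence}, Probab. Theory Related Fields \textbf{171} (2018).

\bibitem{Du} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988).

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{The subconvexity problem for Artin $L$-functions}, Invent. Math. \textbf{149} (2002).

\bibitem{FW} B. Feigon and D. Whitehouse, \emph{Averages of central $L$-values of Hilbert modular forms with an application to subconvexity}, Duke Math. J. \textbf{149} (2009).

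\bibitem{GS} A. Ghosh and P. Sarnak, \emph{Real zeros of holomorphic Hecke cusp forms}, J. Eur. Math. Soc. \textbf{14} (2012).

\bibitem{GKS} S. Gun, W. Kohnen and K. Soundararajan, \emph{Large Fourier coefficients of half-integer weight modular forms}, Amer. J. Math. \textbf{146} (2024).

\bibitem{HL} W. Heap and J. Li, \emph{Simultaneous extreme values of zeta and $L$-functions}, arXiv preprint (2023).

\bibitem{HS} R. Holowinsky and K. Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. \textbf{172} (2010).

\bibitem{Hu} P. Humphries, \emph{Equidistribution in shrinking sets and $L^4$-norm bounds for automorphic forms}, Math. Ann. \textbf{371} (2018).

\bibitem{Iw} H. Iwaniec, \emph{Topics in classical automorphic forms}, Amer. Math. Soc., 1997.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. \textbf{141} (1995).

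\bibitem{La} Y.-K. Lau, \emph{An omega result for supremum norms of Hecke-eigenforms in the level aspect}, Sci. China Math. \textbf{53} (2010).

\bibitem{LMR} S. Lester, K. Matom\"aki and M. Radziwi\l\l, \emph{Small scale distribution of zeros and mass of modular forms}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem{MSD} B. Mazur and P. Swinnerton-Dyer, \emph{Arithmetic of Weil curves}, Invent. Math. \textbf{25} (1974).

\bibitem{MR} P. Michel and D. Ramakrishnan, \emph{Consequences of the Gross--Zagier formulae: stability of average $L$-values, subconvexity, and non-vanishing mod $p$}, in: Number theory, analysis and geometry, Springer, 2012.

\bibitem{Mi} D. Mili\'cevi\'c, \emph{Large values of eigenfunctions on arithmetic hyperbolic surfaces}, Duke Math. J. \textbf{155} (2010).

\bibitem{Ne} P. Nelson, \emph{Equidistribution of cusp forms in the level aspect}, Duke Math. J. \textbf{160} (2011).

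\bibitem{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{Ru} Z. Rudnick, \emph{On the asymptotic distribution of zeros of modular forms}, Int. Math. Res. Not. (2005).

\bibitem{Se} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. \textbf{8} (1965).

\bibitem{ST} M. Sodin and B. Tsirelson, \emph{Random complex zeroes, III. Decay of the hole probability}, Israel J. Math. \textbf{147} (2005).

\bibitem{So} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. \textbf{342} (2008).

\bibitem{TZ} J. Thorner and A. Zaman, \emph{An unconditional $GL_n$ large sieve}, Adv. Math. \textbf{378} (2021).

\bibitem{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985).

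\end{thebibliography}

\end{document}
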